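\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,top=3.5cm,bottom=3.5cm,left=3cm,right=3cm]{geometry}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\K{{\mathbb K}}
\def\OO{{\mathcal O}}
\def\AA{{\mathcal A}}
\def\FF{{\mathcal F}}
\def\GG{{\mathcal G}}
\def\HH{{\mathcal H}}
\def\II{{\mathcal I}}
\def\JJ{{\mathcal J}}
\def\PP{{\mathcal P}}
\def\l{{\underline{\textit{l}}}}
\def\eps{{\epsilon}}
\def\la{{\langle}}
\def\ra{{\rangle}}
\def\Db{\mathrm{D}^b}
\def\ch{\mathrm{ch}}
\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\Pic{\mathrm{Pic}}
\def\Supp{\mathrm{Supp}}
\def\Imm{\mathrm{Im}\,}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

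\begin{document}

\title[A Reider-type theorem for abelian varieties]{A Reider-type theorem for abelian varieties of any dimension and characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an ample line bundle $L$ on a $g$-dimensional abelian variety is $k$-very ample if $(L^d\cdot V)>2(k+1)(20g+10)^d$ for every subvariety $V$ of dimension $d\geq 1$. The order of growth is optimal in both $k$ and $g$, and the ground field has arbitrary characteristic. If only curves violate a condition of this kind, the obstruction is a curve satisfying the inequalities of Reider and Beltrametti--Sommese. We deduce numerical bounds for the basepoint-freeness threshold and for the property $(N_p)$. The proof uses Bridgeland stability in place of Nadel vanishing, which fails on abelian surfaces in characteristic two.
\end{abstract}

\maketitle

\setlength{\parskip}{.1 in}

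\section{Introduction}

The ground field $\K$ is algebraically closed, of any characteristic. Let $(A,\l)$ be a polarized abelian variety of dimension $g$, and let $L$ be a line bundle in the class $\l$. The \emph{basepoint-freeness threshold} of Jiang and Pareschi (\cite{jipa}) is the number
\[
\eps_1(\l)=\inf\{x\in\Q\ |\ \II_0\la x\l\ra\ \textrm{is}\ IT(0)\},
\]
where $\II_0$ is the ideal sheaf of the origin. Caucci showed that it controls the projective geometry of $(A,L)$:

\noindent (a) \emph{if $\eps_1(\l)<\frac{1}{p+2}$, then $L$ satisfies the property $(N_p)$} (\cite{ca1} Theorem 1.1);\\
(b) \emph{if $\eps_1(\l)<\frac{m}{k+1}$, then $L^m$ is $k$-jet very ample} (\cite{ca2}).

To apply these results to an arbitrary polarization, one has to bound $\eps_1(\l)$ by intersection numbers. Following Ito (\cite{ito1}), Caucci asked whether $\eps_1(\l)$ is at most the maximum of $\dim B/(L^{\dim B}\cdot B)^{1/\dim B}$ over the non-zero abelian subvarieties $B$. Over $\C$, Ito proved this for $g\leq 3$ (\cite{ito1}, \cite{ito2}), and Jiang obtained a bound of the same kind, with a larger constant, in every dimension (\cite{ji}).

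The model for such statements is the theorem of Reider (\cite{re}) and Beltrametti--Sommese (\cite{bs}). On a complex abelian surface with $(L^2)\geq 4k+5$, it says that either $L$ is $k$-very ample, or there is an effective divisor $C$ with
\begin{equation}\label{reider}
(L\cdot C)-(k+1)\leq (C^2)<\tfrac12(L\cdot C).
\end{equation}
The higher dimensional results above fall short of this model in two ways. First, they rest on Nadel vanishing, hence on characteristic zero. Second, the hypothesis $\eps_1(\l)<\frac1{k+1}$ forces $(L^g)>g!(k+1)^g$, whereas Reider's hypothesis is linear in $k$. In this paper we give a criterion with neither limitation.

Let us fix the terminology. We say that $L$ \emph{separates} a finite subscheme $T$ if the map $H^0(A,L)\to H^0(T,L|_T)$ is surjective, and that $L$ is \emph{$k$-very ample} if it separates every subscheme of length $k+1$, reduced or not. We put
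\[
c_g:=10(2g+1).
\]

\begin{theorem}\label{main1}
Let $T\subset A$ be a finite subscheme of length $n\geq 1$, and let $x$ be a positive rational number. If
\begin{equation}\label{hyp}
x^d(L^d\cdot V)>2n\,c_g^{\,d}
\end{equation}
for every subvariety $V\subseteq A$ of dimension $d\geq 1$, then $\II_T\la x\l\ra$ is $IT(0)$. In particular, $L$ is $k$-very ample if $(L^d\cdot V)>2(k+1)c_g^{\,d}$ for all such $V$.
\end{theorem}

\begin{corollary}\label{syz}
Let $\rho(\l)$ be the maximum of $(L^d\cdot V)^{-1/d}$ over the subvarieties $V$ of dimension $d\geq1$. Then
\[
\rho(\l)\leq\eps_1(\l)\leq 2c_g\,\rho(\l).
\]
If $(L^d\cdot V)>2\big((p+2)c_g\big)^d$ for all such $V$, then $L$ satisfies the property $(N_p)$.
\end{corollary}
\begin{proof}
By (b), the Seshadri constant of $L$ is at least $\eps_1(\l)^{-1}$, which gives the lower bound. Theorem \ref{main1} with $n=1$ gives $\eps_1(\l)\leq c_g\max_V\big(2/(L^d\cdot V)\big)^{1/d}$. This implies the upper bound and, by (a), the last assertion.
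\end{proof}

The shape of (\ref{hyp}) is optimal. On a very general complex abelian variety of type $(1,\ldots,1,k)$, the class of a subvariety of dimension $d\geq 1$ is an integral multiple of $L^{g-d}/(g-d)!$. Hence
\[
(L^d\cdot V)\geq k\,\frac{g!}{(g-d)!}\geq k\,(g/e)^d,
\]
and yet $L$ is not $k$-very ample, because $h^0(L)=k$. So the dependence on $n$ has to be at least linear, and $c_g$ has to grow at least linearly in $g$.

For curves we can say much more. A \emph{Cohen--Macaulay curve} will be a closed subscheme $C$ of pure dimension one without embedded points, and $p_a(C):=1-\chi(\OO_C)$.

\begin{theorem}\label{main2}
Let $0<\theta<\frac12$, and assume that $\theta^d(L^d\cdot V)>2n\,c_g^{\,d}$ for every subvariety $V$ of dimension $d\geq 2$. If $L$ does not separate a subscheme $T$ of length $n$, then there is a Cohen--Macaulay curve $C\subseteq A$ such that $L|_C$ does not separate $T\cap C$ and
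\[
(L\cdot C)-n\ \leq\ 2p_a(C)-2\ \leq\ 2\theta\,(L\cdot C).
\]
In particular $(L\cdot C)\leq n/(1-2\theta)$.
\end{theorem}

On an abelian surface $2p_a(C)-2=(C^2)$, so the case $\theta=\frac14$ extends (\ref{reider}) to all dimensions and characteristics. It follows that the order of very ampleness of a polarization is governed by its curves.

\begin{corollary}\label{curves}
Let $\delta(\l)$ be the least degree of a curve in $A$, and let $n(\l)$ be the least length of a finite subscheme that $L$ does not separate.\\
(1) One has $\delta(\l)/(2c_g^{\,g})\leq n(\l)\leq\delta(\l)$.\\
(2) If $\delta(\l)>2k+2$ and $\eps_1(\l)<1/(4c_g\sqrt{2k+2})$, then $L$ is $k$-very ample.
\end{corollary}
\begin{proof}
(1) Cutting $V$ with $d-1$ general translates of a divisor in $|L|$, we see that $(L^d\cdot V)\geq\delta(\l)$. So the lower bound follows from Theorem \ref{main1}. Now let $C$ be an integral curve of degree $\delta(\l)$. If $C$ lies in the base locus of $L$, then $n(\l)=1$. Otherwise a section of $L$ cuts on $C$ a scheme of length $\delta(\l)$, which imposes at most $h^0(L|_C)-1$ conditions. Since $C$ is not rational, $h^0(L|_C)\leq\delta(\l)$.

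(2) By Corollary \ref{syz} we have $(L^d\cdot V)\geq\eps_1(\l)^{-d}$. Hence Theorem \ref{main2} applies with $\theta=\frac14$ and $n=k+1$.
\end{proof}

Thus, in the absence of curves of small degree, a threshold of order $k^{-1/2}$ is enough for $k$-very ampleness, where (b) asks for $k^{-1}$. The exponent is sharp: a very general complex abelian surface of type $(1,k+2)$ has $\delta(\l)=2k+4$ and $\eps_1(\l)\leq\sqrt{2/(k+2)}$, and it is not $k$-very ample (\cite{basz}).

The complex arguments cannot simply be repeated in positive characteristic. They go through the inequality $\eps_1(\l)\leq r(\l)$ of \cite{ca1}, Proposition 1.4. Here $r(\l)$ is the infimum of those $r$ for which there is an effective $\Q$-divisor $D$ with $r\l-D$ ample and multiplier ideal $\JJ(A,D)=\II_0$.

\begin{proposition}\label{cusp}
In characteristic two there are polarized abelian surfaces with $r(\l)\leq\frac56$ and $\eps_1(\l)=1$.
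\end{proposition}

We stress that this paper does not answer Caucci's question as it was posed. Our criteria involve all subvarieties, not only the abelian ones, and the absolute constant in $c_g$ is certainly too large. For the threshold of a complex abelian variety, the bounds of \cite{ito2} and \cite{ji} are better than Corollary \ref{syz}. What is gained here is the linear dependence on the length, for arbitrary finite schemes, and the independence of the characteristic.

The proof runs as follows. After pulling back $T$ by a multiplication map, we choose a Bridgeland stability condition whose heart contains $\OO_A$, $\OO_T$ and the pullback of $L^{-1}[g]$. Let $Q$ be the image of $\OO_A\to\OO_T$ in this heart. Its mass is at most the length of $T$, and its support is invariant under the covering group. We then bound the degree of this support by the mass. For the usual central charges $-\int e^{-(b+ia)L}\ch$ this gives a constant which is quadratic in $g$. To get a linear one, we use a central charge built from a Hermite polynomial.

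Stability conditions were applied to Reider's theorem by Arcara--Bertram (\cite{ab}) and, conditionally, to threefolds in \cite{bbmt}. Lahoz and Rojas used them to compute cohomological rank functions of abelian surfaces (\cite{laro}, \cite{ro}). We rely on Li's construction of stability conditions on projective varieties (\cite{li}), extended to arbitrary fields in \cite{lll}. Families of stability conditions indexed by polynomials, like the one built in \S3, were conjectured in \cite{lireal}. Our construction imitates the proof of the Grace--Walsh--Szeg\H{o} theorem by partial symmetrization (\cite{bb}).

The plan of the paper is the following. In \S2 we collect some facts about deformations of stability conditions, and about stability conditions on abelian varieties.

In \S3 we show that central charges on a power of an elliptic curve can be symmetrized.

In \S4 we pass to projective space and prove the inequality between degrees and masses.

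In \S5 we prove Theorems \ref{main1} and \ref{main2}, and Proposition \ref{cusp}.

\vskip0.3truecm\noindent\textbf{Notation.}
Subvarieties are closed and integral, and functors between derived categories are derived. We write $\mu_b$ for the multiplication by $b$ on $A$. Given a coherent sheaf $\FF$ and $x=\frac ab$, the $\Q$-twisted sheaf $\FF\la x\l\ra$ is $IT(0)$ if $H^j(A,\mu_b^*\FF\otimes M)=0$ for all $j>0$ and all line bundles $M$ in the class $ab\,\l$. This condition depends only on $x$, and it persists when $x$ increases (\cite{ca1} \S3).

\section{Stability conditions on abelian varieties}

Let $X$ be a smooth projective variety. A stability condition $\sigma=(Z,\PP)$ on $\Db(X)$ (\cite{br}) is always assumed to satisfy the support property with respect to a lattice $\Lambda$ which is a quotient of the numerical Grothendieck group. It has \emph{full support} if $\Lambda$ can be taken to be the whole numerical Grothendieck group.

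Given an object $F$, we denote by $\phi^+_\sigma(F)$ and $\phi^-_\sigma(F)$ the largest and smallest phases of its Harder--Narasimhan (HN) factors $F_j$. Its \emph{mass} is $m_\sigma(F):=\sum_j|Z(F_j)|$. The mass is additive on direct sums and subadditive on exact triangles (\cite{ik} Proposition 3.3).

We use Bridgeland's deformation theorem in the following form (\cite{br} Theorem 7.1, \cite{bms} Proposition A.5). The map $\sigma\mapsto Z$ is a local homeomorphism to $\Hom(\Lambda,\C)$. Suppose that a quadratic form $q$ on $\Lambda_\R$ is non-negative on $\sigma$-semistable objects, and let $Z_t$ be a path starting at $Z$ such that $q$ is negative definite on each $\ker Z_t$. Then the path lifts uniquely to a path $\sigma_t$ starting at $\sigma$, and $q$ is non-negative on $\sigma_t$-semistable objects.

Fix $Z,W\in\Hom(\Lambda,\C)$ and put $Z_u:=Z+uW$ for $u\in\C$. Let $\sigma$ have central charge $Z_c$. An open round disc $D\ni c$ will be called \emph{free for} $\sigma$ if $Z_u(F)\neq0$ for all $u\in D$ and all $\sigma$-semistable $F$. By the support property, small discs around $c$ are free.

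\begin{lemma}\label{discs}
(1) If $D$ is free for $\sigma$, then $\sigma$ belongs to a unique continuous family $(\sigma_u)_{u\in D}$ with central charges $Z_u$, and $D$ is free for every $\sigma_u$.\\
(2) Let $(\sigma_u)_{|u|<\rho}$ be a continuous family with central charges $Z_u$. Then $\rho\,|W(F)|\leq|Z(F)|$ for all $\sigma_0$-semistable $F$.\\
(3) Let $\sigma$ have central charge $Z$, and assume that $\Imm\big(W(F)/Z(F)\big)\geq0$ for all $\sigma$-semistable $F$. Then $Z_u$ is the central charge of a stability condition whenever $\Imm u<0$.
\end{lemma}
\begin{proof}
(1) Let $D$ have centre $u_0$ and radius $r$. It is free exactly when the form $q:=|Z_{u_0}|^2-r^2|W|^2$ is non-negative on semistable objects. For $u\in D$, the restriction of $q$ to $\ker Z_u$ is $(|u-u_0|^2-r^2)|W|^2$. This is non-positive, and it vanishes only where $W=Z=0$. Let $q_0$ be a form giving the support property of $\sigma$. By compactness, if $\eta>0$ is small, then $q+\eta q_0$ is negative definite on $\ker Z_u$ for all $u$ in a given closed subdisc of $D$. Apply the deformation theorem and let $\eta\to0$.

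(2) Let $r>0$ be the infimum of the numbers $|Z(F)/W(F)|$, and suppose that $r<\rho$. The disc $D=\{|u|<r\}$ is free for $\sigma_0$, and some $u_1\in\partial D$ lies in the closure of the set of zeros $-Z(F)/W(F)$. Take a small disc $D'\ni u_1$ which is free for $\sigma_{u_1}$, and a point $c\in D\cap D'$ on the segment $[0,u_1]$. By (1), both $D$ and $D'$ are free for $\sigma_c$. The closed disc with diameter $[0,u_1]$ lies in $D\cup D'$, and so does a slightly larger open disc $D''$. Then $D''$ is free for $\sigma_c$, hence for $\sigma_0$ by (1). This contradicts $u_1\in D''$.

(3) The zeros $-Z(F)/W(F)$ lie in the closed upper half-plane and stay away from $0$. So the closed disc through $u$ which is tangent to $\R$ at $0$ lies in a free disc, and (1) applies.
\end{proof}

\begin{lemma}\label{lip}
Let $(\sigma_t)_{t\in\R}$ be a continuous path with smoothly varying central charges $Z_t$. Assume that $|\frac{d}{dt}Z_t(F)|\leq a|Z_t(F)|$ for all $t$ and all $\sigma_t$-semistable $F$. Then, for every non-zero object $F$,
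\[
|\phi^\pm_{\sigma_t}(F)-\phi^\pm_{\sigma_0}(F)|\leq a|t|/\pi,\qquad m_{\sigma_t}(F)\leq e^{a|t|}m_{\sigma_0}(F).
\]
\end{lemma}
\begin{proof}
By the support property, $|Z_{t+s}-Z_t|\leq(a|s|+o(s))|Z_t|$ uniformly on $\sigma_t$-semistable objects. By \cite{br}, Theorem 7.1, the two slicings are then at distance at most $(a|s|+o(s))/\pi$. In particular, a $\sigma_t$-semistable object $F$ satisfies
\[
m_{\sigma_{t+s}}(F)\leq(1+O(s^2))|Z_{t+s}(F)|\leq(1+a|s|+o(s))\,m_{\sigma_t}(F).
\]
The inequality between the outer terms extends to all objects by subadditivity. Both assertions follow by integration.
\end{proof}

From now on in this section, $X$ is an abelian variety and $\sigma=(Z,\PP)$ is any stability condition on $\Db(X)$.

\begin{theorem}[\cite{po} Theorem 3.5.1]\label{inv}
Each $\PP(\phi)$ is preserved by translations and by tensor product with elements of $\Pic^0X$.\footnote{The characteristic plays no role. Invariance is a closed condition, so we may assume that $Z$ is rational. Let $\phi$ be a phase of rational slope. By the open heart property (\cite{ap} Proposition 3.3.2), the elements $\gamma\in X\times\Pic^0X$ with $\gamma F\in\PP(>\phi)$ form a Zariski open set. Passing to the dual stability condition, the same holds for $\PP(<\phi)$. If $F\in\PP(>\phi)$ and $G\in\PP(<\phi)$, taking $\gamma'$ general gives $\Hom(\gamma F,G)=\Hom(\gamma'\gamma F,\gamma'G)=0$ for every $\gamma$. The invariance follows.}
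\end{theorem}

The following consequences are essentially known (compare \cite{li} Lemma 2.3 and \cite{flz} \S2). We give proofs that are valid in every characteristic.

\begin{lemma}\label{ab}
Let $F\in\PP(\phi)$.\\
(1) If $Y$ is a fibre of a surjective homomorphism from $X$ to an elliptic curve, then $F\otimes\OO_Y\in\PP([\phi,\phi+1])$.\\
(2) If $\Gamma\subseteq X$ is an elliptic curve through the origin, then the Pontryagin product $F*\OO_\Gamma$ lies in $\PP([\phi-1,\phi])$.\\
(3) Skyscraper sheaves and line bundles are semistable.
\end{lemma}
\begin{proof}
(1) Write $Y=f^{-1}(y)$, with $f:X\to E$. Let $G\in\PP(<\phi)$ and $K:=f_*(F^\vee\otimes G)$. By Theorem \ref{inv}, $H^j(E,K\otimes P)=0$ for all $j\leq0$ and all $P\in\Pic^0E$. The complex $K$ is the direct sum of its shifted cohomology sheaves. So for $j<0$ the sheaf $\HH^j(K)$ has zero Fourier--Mukai transform, hence it vanishes, while $\HH^0(K)$ is torsion-free. Therefore
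\[
\Hom(F\otimes\OO_Y,G)=\Hom(\OO_y,K)=0,
\]
which is the lower bound. If instead $G\in\PP(>\phi+1)$, then $\Hom(G,F\otimes\OO_Y)=\Hom(G\otimes\OO_Y,F[1])$ vanishes by the lower bound.

(2) The Fourier--Mukai transform $\Phi$ sends $F*\OO_\Gamma$ to $\Phi(F)\otimes\OO_Y[-1]$, where $Y$ is the kernel of $\Pic^0X\to\Pic^0\Gamma$ (\cite{mukai} \S3). Apply (1) to the stability condition $\Phi(\sigma)$.

(3) A line bundle is sent to a skyscraper sheaf by an equivalence with $\Db(\Pic^0X)$, so it is enough to treat $\OO_y$. By Theorem \ref{inv}, the HN factors $G_j$ of $\OO_y$ are invariant under $\Pic^0X$. A sheaf with this invariance has finite support, as one sees by pulling it back to a smooth curve, dividing by the torsion and taking the determinant. The summands of the $G_j$ supported away from $y$ would give a HN filtration of $0$, so each $G_j$ is supported at $y$.

There is a non-zero map between any two non-zero sheaves supported at $y$. Since $G_j$ has no negative self-extensions, it follows that $G_j=T_j[n_j]$ for a sheaf $T_j$, and then that all the $T_j$ have the same phase. So the $n_j$ are strictly decreasing, the $T_j$ are the cohomology sheaves of $\OO_y$, and there is only one factor.
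\end{proof}

\section{Symmetrization on a power of an elliptic curve}

Let $E$ be an elliptic curve and $X=E^N$. Let $H_j$ be the divisor $\{x_j=0\}$, with numerical class $h_j$, and let
\[
R:=\C[h_1,\ldots,h_N]/(h_1^2,\ldots,h_N^2).
\]
For a numerical cycle class $\zeta$ with complex coefficients, put $Z_\zeta(F):=-\int_X\zeta\cdot\ch(F)$. Let $\Lambda\cong\Z^{2^N}$ be the lattice of multidegrees, so that $\Hom(\Lambda,\C)=\{Z_\zeta\ |\ \zeta\in R\}$. We call $\zeta\in R$ \emph{admissible} if $Z_\zeta$ is the central charge of a stability condition with respect to $\Lambda$. The admissible classes form an open subset of $R$, invariant under $\C^*$ and under the symmetric group $S_N$.

The starting point is the following result of \cite{liu}, \cite{flz} and \cite{lmpsz}. It is stated in this form in \cite{li}, Theorems 5.1 and 5.2, and it is proved over an arbitrary field in \cite{lll}, \S4.

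\begin{theorem}\label{known}
(1) The class $\prod_j(1-iah_j)$ is admissible for every rational $a>0$.\\
(2) For a stability condition with respect to $\Lambda$, all skyscraper sheaves are stable of the same phase. This phase and the central charge determine the stability condition.
\end{theorem}

By (2), the stability conditions with respect to $\Lambda$ form a covering space of the set of admissible classes, and two of them with the same central charge differ by an even shift. So an admissible class $\zeta$ has a well defined mass function $m_\zeta$.

\begin{lemma}\label{adm}
Let $\zeta$ be admissible, and let $\rho>0$.\\
(1) If $\eta\in R$ and $\zeta+u\eta$ is admissible for $|u|<\rho$, then $\rho\,|Z_\eta(F)|\leq m_\zeta(F)$ for all $F$.\\
(2) The class $(1+uh_j)\zeta$ is admissible whenever $\Imm u<0$.\\
(3) If $(1+i\rho h_j)\zeta$ is admissible, then $m_\zeta(F(\pm H_j))\leq e^{1/\rho}m_\zeta(F)$ for all $F$.\\
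(4) The stability conditions with central charge $Z_\zeta$ have full support.
\end{lemma}
\begin{proof}
For (1), lift the disc to the covering space and use Lemma \ref{discs} (2). Since $Z_{h_j\zeta}(F)=Z_\zeta(F\otimes\OO_{H_j})$, item (2) follows from Lemma \ref{ab} (1) and Lemma \ref{discs} (3).

(3) By (2), the class $(1+uh_j)\zeta$ is admissible for $\Imm u<\rho$. By (1), Lemma \ref{lip} applies to the path $(1+th_j)\zeta$ with $a=1/\rho$. At $t=\pm1$ the central charge is $F\mapsto Z_\zeta(F(\pm H_j))$, so the mass function is $F\mapsto m_\zeta(F(\pm H_j))$.

(4) The hypothesis of (3) holds for small $\rho$. The powers of the ample line bundle $\OO_X(\sum H_j)$ generate $\Db(X)$ under shifts, cones and direct summands. Hence, for every $G\in\Db(X)$, there is a constant $C_G$ with
\[
|Z_\zeta(F\otimes G)|\leq m_\zeta(F\otimes G)\leq C_G\,m_\zeta(F)\quad\textrm{for all}\ F.
\]
The constant term of $\zeta$ is non-zero, because skyscraper sheaves are stable. So $\zeta$ is invertible, and the functionals $Z_\zeta(-\otimes G)$ span the complex dual of the numerical Grothendieck group.
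\end{proof}

Let $s\in S_N$ be a transposition. For $\zeta\in R$ and $\lambda\in\R$, write
\[
\zeta^\pm:=\tfrac12(\zeta\pm s\zeta),\qquad\zeta_\lambda:=\zeta^++\lambda\zeta^-.
\]
The main point of this section is the following

\begin{proposition}\label{partial}
If $\zeta$ is admissible, then $\zeta_\lambda$ is admissible for all $\lambda\in[-1,1]$.
\end{proposition}
\begin{proof}
We may assume that $s=(1\,2)$. Since $\zeta_{-\lambda}=s\zeta_\lambda$, we may also assume that $\lambda\geq0$.

\emph{Step 1: $\lambda>0$.} Consider the divisors $\Delta=\{x_1=x_2\}$ and $\Delta'=\{x_1=-x_2\}$, and the elliptic curve $\Gamma=\{(y,-y,0,\ldots,0)\}$. Define an operator on numerical classes by
\[
J\xi:=\tfrac12(\Delta\cdot\xi-\Gamma*\xi).
\]
The Pontryagin product with $\Gamma$ is push-forward followed by pullback along $X\to X/\Gamma$, so it is self-adjoint. Thus $2Z_{J\xi}(F)=Z_\xi(F\otimes\OO_\Delta)-Z_\xi(F*\OO_\Gamma)$. Let $U$ be the open set of numerical classes $\xi$ such that $Z_\xi$ is the central charge of a stability condition with full support. By Lemma \ref{adm} (4), $U\cap R$ is the set of admissible classes. By Lemma \ref{ab} (1), (2) and Lemma \ref{discs} (3),
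\begin{equation}\label{JU}
(1+uJ)U\subseteq U\quad\textrm{if}\ \ \Imm u<0.
\end{equation}

The operator $J$ commutes with the multiplication by $h_3,\ldots,h_N$. A computation on $E\times E$ gives
\begin{gather*}
2J(1)=\Delta,\qquad 2J(h_1)=2J(h_2)=h_1h_2-1,\qquad 2J(h_1h_2)=-\Delta',\\
2J(\Delta)=-4,\qquad 2J(\Delta')=4h_1h_2.
\end{gather*}
Since $\Delta+\Delta'=2h_1+2h_2$, we get $J\zeta^-=0$ and $J^2\zeta^+=-\zeta^+$. For $t\in\R$ and $\eta\geq0$, consider the operator
\[
S_\eta:=\big(1+(t-i\eta)J\big)\big(1-(t+i\eta)J\big)
\]
on the span of $\zeta^-$, $\zeta^+$ and $J\zeta^+$. Here $S_0=1-t^2J^2$ is invertible. For small $\eta>0$ the class $S_\eta^{-1}S_0\zeta$ is close to $\zeta$, so it lies in $U$. By (\ref{JU}),
\[
S_0\zeta=(1+t^2)\zeta^++\zeta^-
\]
lies in $U$ as well. Hence $\zeta_\lambda$ is admissible for $\lambda=(1+t^2)^{-1}$.

\emph{Step 2: $\lambda=0$.} We show that the support property holds uniformly for $\lambda\in(0,1]$. Let $\xi$ run over a basis of the $s$-invariant part of $R$. Choose $\rho>0$ so small that the classes $\zeta+u\xi$ with $|u|<\rho$, and the class $(1+i\rho h_1)(1+i\rho h_2)\zeta$, are admissible. Applying Step 1 to them, we see that
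\[
\zeta_\lambda+u\xi\qquad\textrm{and}\qquad(1+i\rho h_1)(1+i\rho h_2)\zeta_\lambda
\]
are admissible for all $\lambda\in(0,1]$. By Lemma \ref{adm} (2), so is $(1+i\rho h_1)\zeta_\lambda$. Now Lemma \ref{adm} (1) and (3) give
\[
\rho\,|Z_\xi(F)|\leq m_{\zeta_\lambda}(F),\qquad\rho\,|Z_{(1+h_1)\xi}(F)|=\rho\,|Z_\xi(F(H_1))|\leq e^{1/\rho}m_{\zeta_\lambda}(F).
\]
The classes $\xi$ and $(1+h_1)\xi$ span $R$. Hence $|Z_{\zeta^-}(F)|\leq C\,m_{\zeta_\lambda}(F)$, with $C>0$ independent of $F$ and $\lambda$. So, in the pencil $Z_{\zeta^+}+uZ_{\zeta^-}$, the disc with centre $\lambda$ and radius $1/C$ is free. It contains $0$ when $\lambda$ is small, and Lemma \ref{discs} (1) concludes the proof.
\end{proof}

\begin{corollary}\label{sym}
If $\tau_1,\ldots,\tau_N$ lie in the open upper half-plane, then the average over $S_N$ of the class $\prod_j(1-\tau_jh_j)$ is admissible.
\end{corollary}
\begin{proof}
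The product is admissible by Theorem \ref{known} (1) and Lemma \ref{adm} (2). By Proposition \ref{partial}, it is enough to write the averaging operator $e_N$ as a product of operators $(1-t)+ts$, with $s$ a transposition and $t\in[0,1]$. Put $v_j:=\frac{1}{j+1}+\frac{j}{j+1}(j\ \,j+1)$. The probability measure $v_1\cdots v_{N-1}$ on $S_N$ sends $N$ to a uniformly distributed element of $\{1,\ldots,N\}$. Hence $e_N=v_1\cdots v_{N-1}e_{N-1}$, and we conclude by induction.
\end{proof}

\section{Masses and degrees in projective space}

We need two criteria for inducing stability conditions along a finite morphism of smooth projective varieties (\cite{po} \S2, \cite{li} Proposition 3.4; see also \cite{lll}).

\noindent (I1) \emph{Let $\varpi:X\to Y$ be finite and surjective, and let $(Z,\PP)$ be a stability condition on $X$ with $\varpi^*\varpi_*\PP(\phi)\subseteq\PP(\leq\phi)$ for all $\phi$. Then $Z\circ\varpi^*$ and the categories $\{F\ |\ \varpi^*F\in\PP(\phi)\}$ form a stability condition on $Y$.}

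\noindent (I2) \emph{Let $\iota:X\to Y$ be a closed embedding, and let $(Z,\PP)$ be a stability condition on $Y$ with $\iota_*\OO_X\otimes\PP(\phi)\subseteq\PP(\geq\phi)$ for all $\phi$. Then $Z\circ\iota_*$ and the categories $\{F\ |\ \iota_*F\in\PP(\phi)\}$ form a stability condition on $X$.}

For a complex polynomial $f$ of degree at most $N$, let $Z_f:K_0(\P^N)\to\C$ be the homomorphism with $Z_f(\OO(t))=-f(t)/N!$ for all $t\in\Z$.

\begin{proposition}\label{family}
To each polynomial $f=\prod_{j=1}^N(t-\tau_j)$ with all $\Imm\tau_j>0$ one can attach, continuously in $f$, a stability condition $\sigma_f$ on $\P^N$ with central charge $Z_f$, in such a way that:\\
(1) a non-zero sheaf of finite length is semistable of phase $1$, and its mass is its length;\\
(2) for $t\in\Z$, the functor $F\mapsto F(t)$ carries $\sigma_{f(\cdot+t)}$ to $\sigma_f$;\\
(3) $\OO(t)$ is semistable of phase $1+\frac1\pi\sum_j\arg(t-\tau_j)$, with arguments taken in $(-\pi,0)$.
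\end{proposition}
\begin{proof}
We follow the descent argument of \cite{li}. Let $\varpi:E^N\to(\P^1)^N\to\P^N$ be the quotient by $G=\{\pm1\}^N\rtimes S_N$, so that $\varpi^*\OO(1)$ has class $2\sum h_j$. Let $\zeta$ be the average of $\prod_j(1-2\tau_jh_j)$. By Corollary \ref{sym} and Theorem \ref{known} (2), there is a unique stability condition $(Z_\zeta,\PP)$ in which points have phase $1$. It depends continuously on $f$, and it is $G$-invariant by uniqueness.

For every $F$, the object $\varpi^*\varpi_*F$ is an iterated extension of objects $\gamma^*F\otimes M^{-1}$, where $\gamma\in G$ and the class of the line bundle $M$ is a non-negative combination of the $h_j$. For the double covers this is the usual sequence given by the ramification divisor. For $(\P^1)^N\to\P^N$ it is \cite{li}, Corollary 4.2, whose proof by double Schubert polynomials works over $\Z$. Lemma \ref{ab} (1) shows that twisting by $-H_j$ preserves $\PP(\leq\phi)$. Together with Theorem \ref{inv} and the $G$-invariance, this verifies the hypothesis of (I1).

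We define $\sigma_f$ as the induced stability condition, with central charge divided by $\deg\varpi=2^NN!$. This central charge is $Z_f$, since $Z_\zeta(\varpi^*\OO(t))=-2^Nf(t)$. Item (1) is clear, and (2) follows from the uniqueness on $E^N$.

By Lemma \ref{ab} (3), $\OO(t)$ is semistable. Its phase differs from the expression in (3) by an even integer, which is independent of $f$ by continuity. For a point $y$ there are non-zero maps $\OO(t)\to\OO_y\to\OO(t)[N]$, so the phase lies in $[1-N,1]$. As $f$ varies, the expression in (3) takes every value in $(1-N,1)$. Hence the even integer is zero.
\end{proof}

We want the phases of the line bundles $\OO(t)$ to run through almost their whole range on a given interval, while $f'/f$ stays as small as possible. Hermite polynomials achieve this up to a constant. They are defined by $u_0=1$, $u_1=z$ and $u_{j+1}=zu_j-ju_{j-1}$. The roots $z_1,\ldots,z_N$ of $u_N$ are real and symmetric about $0$, and
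\[
u_N'=Nu_{N-1},\qquad u_N''=zu_N'-Nu_N.
\]

\begin{lemma}\label{hermite}
Let $\psi:=u_N'/u_N=\sum_j(z-z_j)^{-1}$.\\
(1) All the $z_j$ are smaller than $2\sqrt N$, and $\psi(2\sqrt N)\leq\sqrt N$.\\
(2) On the line $\Imm z=-1/\sqrt N$ one has $|\psi|\leq\frac{1+\sqrt5}{2}\sqrt N$.
\end{lemma}
\begin{proof}
(1) For real $z\geq2\sqrt N$, the recurrence shows inductively that $u_j(z)/u_{j-1}(z)\geq\sqrt N$ for $1\leq j\leq N$. Both claims follow.

(2) On this line $\sqrt N\,\Imm\psi=\sum_j|z-z_j|^{-2}\geq|\psi'|$. The differential equation reads $\psi+N/\psi=z-\psi'/\psi$. Taking imaginary parts gives
\[
\Big(1-\frac{N}{|\psi|^2}\Big)\Imm\psi\leq\frac{|\psi'|}{|\psi|}\leq\frac{\sqrt N}{|\psi|}\,\Imm\psi.
\]
Since $\Imm\psi>0$, we obtain $|\psi|^2-\sqrt N|\psi|-N\leq0$.
\end{proof}

\begin{proposition}\label{degree}
For every sufficiently large integer $q$, there is a stability condition $\sigma$ on $\P^N$, of the form $\sigma_f$, with the following properties.\\
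(1) The phase of $\OO$ is greater than $\frac23$, and the phase of $\omega_{\P^N}(-q)[N]$ is smaller than $\frac43$.\\
(2) Put $a:=13N/(2q)$. For all $t\in\Z$ and all non-zero $F$,
\[
|\phi_\sigma^\pm(F(t))-\phi_\sigma^\pm(F)|\leq a|t|/\pi,\qquad m_\sigma(F(t))\leq e^{a|t|}m_\sigma(F).
\]
(3) If $\Supp\,F$ has dimension $d$, and $V$ is the reduced union of its $d$-dimensional components, then
\[
\deg V\leq2\,(10N/q)^d\,m_\sigma(F).
\]
\end{proposition}
\begin{proof}
Put $q':=q+N+1$ and
\[
z(t):=2\sqrt N\Big(1+\frac{2t}{q'}\Big)-\frac{i}{\sqrt N}.
\]
Let $f$ be the monic multiple of $u_N(z(t))$. Its roots $\tau_j$ lie in the upper half-plane, and we take $\sigma=\sigma_f$.

(1) By Lemma \ref{hermite} (1),
\[
-\sum_j\arg(-\tau_j)=\sum_j\arctan\frac{1}{\sqrt N(2\sqrt N-z_j)}\leq\frac{\psi(2\sqrt N)}{\sqrt N}\leq1.
\]
So the phase of $\OO$ is at least $1-\frac1\pi$. By symmetry, the phase of $\OO(-q')$ is at most $1-N+\frac1\pi$.

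(2) By Lemma \ref{hermite} (2), on the real line we have $|f'/f|\leq2(1+\sqrt5)N/q'<a$. So, for $|u|<1/a$, the monic polynomial $f+uf'$ has no real root, and by continuity all its roots lie in the upper half-plane. The same holds for every real translate $f_t:=f(\cdot+t)$. By Lemma \ref{discs} (2), $|Z_{f_t'}|\leq a|Z_{f_t}|$ on $\sigma_{f_t}$-semistable objects. Now apply Lemma \ref{lip} to the path $\sigma_{f_t}$, and use Proposition \ref{family} (2).

(3) Let $Y$ be the intersection of $d$ general hypersurfaces of even degree $2s$. The object $F(ds)\otimes\OO_Y$ has finite support, containing the $(2s)^d\deg V$ points of $V\cap Y$. By Proposition \ref{family} (1), its HN factors are its shifted cohomology sheaves, so its mass is at least the number of these points. On the other hand, the Koszul resolution of $\OO_Y$ and (2) bound this mass by
\[
\sum_{j=0}^d\binom dj m_\sigma\big(F((d-2j)s)\big)\leq\sum_{j=0}^d\binom dj e^{as|d-2j|}m_\sigma(F)\leq2\,(2\cosh as)^d\,m_\sigma(F).
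\]
Hence $\deg V\leq2\,(\cosh(as)/s)^d\,m_\sigma(F)$. When $q$ is large we can choose the integer $s$ with $as$ close to $1.2$. Then $\cosh(as)/s<1.52\,a<10N/q$.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}

Both theorems come from the next statement.

\begin{proposition}\label{key}
Let $T\subset A$ be a subscheme of length $n\geq1$, and let $x$ be a positive rational number. Assume that (\ref{hyp}) holds for all subvarieties of dimension $d\geq2$. Then there is a closed subscheme $W\supseteq T$, of dimension at most one, such that $\II_W\la x\l\ra$ is $IT(0)$. If (\ref{hyp}) also holds for curves, then $W$ can be taken finite.
\end{proposition}
\begin{proof}
The hypotheses survive a small decrease of $x$. So we may assume that the denominator of $x/3$ is prime to the characteristic. Let $b$ be a large multiple of this denominator, again prime to the characteristic, and put $q:=xb^2/3$ and $N:=2g+1$. Since $L^3$ is very ample, by generic projection there is an embedding $\iota:A\to\P^N$ with $\iota^*\OO(1)=L^3$. It does not depend on $b$.

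\emph{Step 1: the stability condition.} Take $\sigma$ as in Proposition \ref{degree}. The ideal sheaf of $A$ has a finite resolution by sums of line bundles $\OO(-j)$, with $0\leq j\leq j_0$ and $j_0$ independent of $b$. For large $b$ we have $aj_0\leq\pi$, so twisting by these line bundles lowers phases by at most $1$. Therefore (I2) applies. We get a stability condition $(Z,\PP)$ on $A$ for which $\iota_*$ preserves phases and masses.

Let $M$ be any line bundle in the class $xb^2\,\l=3q\,\l$. By Lemma \ref{ab} (3), $\OO_A$ and $M^{-1}[g]$ are semistable. By Theorem \ref{inv}, the latter has the same phase as $L^{-3q}[g]$. There are non-zero maps $\OO_{\P^N}\to\iota_*\OO_A\to\OO_y$ for $y\in A$. Since $H^g(A,\OO_A)\neq0$, Serre duality also gives a non-zero map $\iota_*L^{-3q}[g]\to\omega_{\P^N}(-q)[N]$. So Proposition \ref{degree} (1) yields
\begin{equation}\label{phases}
\tfrac23<\phi(\OO_A)\leq1,\qquad\phi(M^{-1}[g])<\tfrac43.
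\end{equation}

\emph{Step 2: the image of the restriction map.} Let $T':=\mu_b^{-1}(T)$, a scheme of length $b^{2g}n$. Both $\OO_A$ and $\OO_{T'}$ lie in the abelian category $\AA:=\PP((\frac13,\frac43])$. Let $K$, $Q$ and $Q'$ be the kernel, the image and the cokernel in $\AA$ of the restriction map $\OO_A\to\OO_{T'}$. For $j>0$ the phases of $K[j]$ are greater than $\frac43$. Hence, by (\ref{phases}),
\begin{equation}\label{vanish}
H^j(A,K\otimes M)=\Hom(K[j],M^{-1}[g])^\vee=0\quad\textrm{for all}\ j>0.
\end{equation}

The object $Q$ is a quotient of $\OO_A$ and a subobject of $\OO_{T'}$, so its phases lie in $[\frac23,1]$. The function $\Imm(e^{-i\pi/3}Z)$ is additive and non-negative on $\AA$. It follows that
\[
\tfrac{\sqrt3}{2}\,m(Q)\leq\Imm\big(e^{-i\pi/3}Z(Q)\big)\leq\Imm\big(e^{-i\pi/3}Z(\OO_{T'})\big)=\tfrac{\sqrt3}{2}\,b^{2g}n.
\]

\emph{Step 3: the support of $Q$.} Translations by points of $\ker\mu_b$ preserve the restriction map, and they preserve $\AA$ by Theorem \ref{inv}. So they preserve $Q$, as a quotient of $\OO_A$. In particular $\Supp\,Q$ is the preimage under $\mu_b$ of a closed subset of $A$. Let $V$ be a component of this subset of maximal dimension $d$. Since $\mu_b$ is \'etale, $\mu_b^{-1}(V)$ is reduced, of degree $3^db^{2g-2d}(L^d\cdot V)$ in $\P^N$. Proposition \ref{degree} (3) bounds this degree by $2(10N/q)^db^{2g}n$. Substituting the value of $q$, we find
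\[
x^d(L^d\cdot V)\leq2n\,c_g^{\,d}.
\]
Therefore $d\leq1$, and $d=0$ if (\ref{hyp}) holds for curves.

\emph{Step 4: $Q$ is a structure sheaf.} Skyscraper sheaves belong to $\AA$. So, for $F\in\AA$ and $j<0$, both $\Hom(F,\OO_y[j])$ and $\Hom(\OO_y,F[j])$ vanish. The first vanishing shows that $F$ has no cohomology sheaves in positive degrees.

Suppose moreover that $F\neq0$ and $\dim\Supp\,F\leq1$, and let $\HH^j(F)$ be the lowest non-zero cohomology sheaf. It has depth at most one at a point $y$ of its support. So one of the groups
\[
\Hom(\OO_y,\HH^j(F))=\Hom(\OO_y,F[j]),\qquad\Ext^1(\OO_y,\HH^j(F))\subseteq\Hom(\OO_y,F[j+1])
\]
is non-zero, and $j\geq-1$.

Applying this to $Q'$, we see from the triangle $Q\to\OO_{T'}\to Q'$ that $Q$ is a sheaf. Since $\HH^1(K)=0$, the map $\OO_A\to Q$ is a surjection of sheaves. Thus $Q=\OO_{W'}$ and $K=\II_{W'}$, for a closed subscheme $W'\supseteq T'$ which is invariant under $\ker\mu_b$. By Galois descent, $W'=\mu_b^{-1}(W)$ with $W\supseteq T$ of dimension $d$. Finally, (\ref{vanish}) says that $\II_W\la x\l\ra$ is $IT(0)$.
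\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Proposition \ref{key} gives a finite scheme $W\supseteq T$ such that $\II_W\la x\l\ra$ is $IT(0)$. The quotient $\II_T/\II_W$ has finite length, so $\II_T\la x\l\ra$ is $IT(0)$ as well. For $x=1$ this gives $H^1(A,\II_T\otimes L)=0$, so $L$ separates $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Choose a rational $x\leq\theta$ for which the hypothesis still holds, and let $W$ be given by Proposition \ref{key}. Since $x<1$, we have $H^1(A,\II_W\otimes L)=0$. By assumption $H^1(A,\II_T\otimes L)\neq0$, so the sheaf $\FF:=(\II_T/\II_W)\otimes L$ has $H^1(W,\FF)\neq0$. Thus $\dim W=1$, and there is a non-zero map from $\FF$ to the dualizing sheaf $\omega_W$.

Let $\GG$ be the image of this map, and let $C$ be the scheme-theoretic support of $\GG$. The sheaf $\omega_W$ has no non-zero subsheaf of finite length, so $C$ is a Cohen--Macaulay curve, and $\GG\subseteq\omega_C$. Away from $T$ the sheaf $\FF$ is $L|_W$, hence $\GG$ is $L|_C$ there. So $\GG$ and $\II_{T\cap C/C}\otimes L$ are both the quotient of $\FF|_C$ by its largest subsheaf of finite length, and they coincide. Moreover $\omega_C/\GG$ has finite length, because $\omega_C$ and $\OO_C$ have the same length at each generic point of $C$. Therefore
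\[
\chi(\OO_C)+(L\cdot C)-n\leq\chi(\GG)\leq\chi(\omega_C)=-\chi(\OO_C),
\]
which is the first inequality.

Since $\II_W\la x\l\ra$ and $\OO_A\la x\l\ra$ are $IT(0)$, so is $\OO_W\la x\l\ra$. As $\dim W=1$, the same holds for its quotient $\OO_C\la x\l\ra$. Hence $\chi(\OO_C)+x(L\cdot C)\geq0$, which gives the second inequality. It also follows that $H^1(C,L|_C)=0$. On the other hand $H^1(C,\GG)\neq0$ by duality, so $L|_C$ does not separate $T\cap C$.
\end{proof}

\subsection{Proof of Proposition \ref{cusp}.}
Assume that $\K$ has characteristic two. Let $\Theta$ be a smooth curve of genus two, embedded in its Jacobian $J$. Choose an infinitesimal subgroup scheme of $J$ of order two, and let $\pi:J\to A$ be the quotient. The divisor $C:=\pi_*\Theta$ satisfies $\pi^*C\equiv2\Theta$, so $(C^2)=4$. It is reduced, since otherwise it would be twice a curve of odd self-intersection.

Thus $\Theta\to C$ is birational and bijective, and $p_a(C)=3$. So $C$ has exactly one singular point, which is unibranch with $\delta$-invariant one, that is, an ordinary cusp. After a translation it is the origin. The usual three blow-ups give $\JJ(A,\frac56C)=\II_0$, so the polarization $\l=[C]$ has $r(\l)\leq\frac56$. But $|C|$ is a pencil with $(C^2)>0$, hence it has base points, and $\eps_1(\l)=1$. \qed

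\end{document}
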